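\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The nodal sets of its eigenfunctions determine\\ a scalar second-order elliptic operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the uniqueness question in the inverse nodal problem in all dimensions. On any bounded domain or closed manifold, the sequence of nodal sets of the eigenfunctions determines a real self-adjoint second-order elliptic operator with smooth coefficients, up to the obvious gauge transformation. In particular it determines a Riemannian metric up to a constant factor, and a potential up to an additive constant. The eigenvalues are not needed, and a set of indices of density zero may be missing. If the nodal sets are given without their order, the conclusion persists unless the geodesic flow has a nontrivial quadratic first integral.
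\end{abstract}

\section{Introduction}

Let $X$ be a bounded connected open subset of $\R^n$, $n\ge2$, and consider the eigenvalue problem
\begin{equation}\label{eq:L}
Lu:=-\rho^{-1}\nabla\cdot a\nabla u+cu=Eu\quad\text{in }X,\qquad u\in H^1_0(X).
\end{equation}
The coefficients are real and smooth near $\bar X$, the density $\rho$ is positive, and the tensor $a$ is symmetric and positive definite. The boundary $\partial X$ is arbitrary. More generally, $X$ may be any connected open subset of a closed manifold $M$, including $M$ itself. Then $L$ is any second-order operator on $M$ with smooth real coefficients and positive definite principal symbol which is symmetric for a smooth positive density. We work in this setting, which contains the first one after extension of the coefficients to a large torus.

Let $u_1,u_2,\dots$ be a real orthonormal basis of eigenfunctions, ordered by their eigenvalues. The nodal set $Z_k=\{x\in X:u_k(x)=0\}$ consists of the points that remain at rest in the $k$-th mode of vibration. It can be observed without measuring any amplitude. The \emph{inverse nodal problem} asks whether these sets determine $L$. We prove that they do, up to a gauge transformation, with no assumption on the domain or on the geodesic flow. The results concern uniqueness; we do not obtain stability estimates.

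Our plan comes from the work of Bal and Uhlmann \cite{BU}, who recover an elliptic operator from the values of several solutions. They identify the leading coefficient at a point, up to a factor, by testing it on a family of solutions modeled on those of the equation with frozen coefficients. The lower-order terms are handled through quotients of solutions, which satisfy an equation with weight $u^2$ and no potential. We follow both steps knowing only where the solutions vanish. The main new ingredient is a rigidity statement for two constant coefficient equations whose solutions have the same sign (Proposition \ref{prop:const}). The richness of the family of local solutions, which comes from Runge approximation in \cite{BU}, comes here from the local Weyl law.

Section \ref{sec:main} states the results. Section \ref{sec:local} contains the analysis at the scale of one wavelength, and section \ref{sec:global} sums that information over the spectrum. Section \ref{sec:appl} treats membranes and negatively curved surfaces.

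In dimension one the problem was introduced and solved by McLaughlin \cite{Mc}; see also \cite{HM89}. In higher dimensions the closest earlier result is that of Hald and McLaughlin \cite{HM96}. They recover a smooth potential on a rectangle whose sides satisfy a Diophantine condition, from a suitable subfamily of nodal lines. A density on a rectangle is considered in \cite{LM}, and a three-dimensional box in \cite{KM}. These works rest on perturbation theory around separated eigenfunctions. We know of no earlier uniqueness theorem valid for all domains or for all anisotropic coefficients. For the different problem in which only the numbers of nodal domains are given, see \cite{GKS,Kl}.

Solutions with a common zero set have been studied in \cite{LoM,LL}, and our Lemma \ref{lem:compact} follows the Harnack chain argument of those papers. Brelot and Choquet \cite{BC} observed that a harmonic polynomial has no nonconstant divisor of constant sign. Murdoch \cite{Mu} used positivity to bound the growth of a harmonic function having the sign of a polynomial. Both ideas enter the proof of Proposition \ref{prop:const}.

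\section{Main results}\label{sec:main}

\paragraph{Gauge transform.} Let $\tau>0$ be smooth, $\alpha>0$ and $\beta\in\R$. The operator
\begin{equation}\label{eq:gauge}
\tilde L=\alpha\,\tau^{-1}L\,\tau+\beta
\end{equation}
has the eigenfunctions $u_k/\tau$, in the same order. We call $L$ and $\tilde L$ \emph{equivalent} if \eqref{eq:gauge} holds on $X$. In terms of \eqref{eq:L}, the transformation reads
\begin{equation}\label{eq:gauge2}
(\rho,a,c)\mapsto(\tau^2\rho,\ \alpha\tau^2a,\ \alpha\tau^{-1}L\tau+\beta).
\end{equation}
Let $p(x,\xi)=|\xi|_g^2$ be the principal symbol of $L$; this defines a metric $g$. After conjugation by a positive function we may, and do, assume that
\[
L=-\Delta_g+q,\qquad q\in C^\infty(M;\R).
\]

\paragraph{Nodal data.} The data are the sets $Z_k$. If some eigenvalues are multiple, any real orthonormal eigenbasis may be used. We denote the eigenvalues by $E_1\le E_2\le\cdots$ and put $\lambda_k=E_k^{1/2}$ for large $k$. Objects attached to a second operator $\tilde L$ on $X$ carry a tilde. A set $\mathcal K\subset\N$ has density one if $\#(\mathcal K\cap[1,N])/N\to1$.

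\paragraph{Main results.}

\begin{theorem}\label{thm:main}
Let $\mathcal K\subset\N$ have density one.

(i) If $Z_k=\tilde Z_k$ for all $k\in\mathcal K$, then $L$ and $\tilde L$ are equivalent.

(ii) If $Y\subset X$ is open and $Z_k\cap Y=\tilde Z_k\cap Y$ for all $k\in\mathcal K$, then $\tilde p=\alpha p$ over $Y$ for a constant $\alpha>0$.
\end{theorem}

The second theorem does not use the order of the nodal sets.

\begin{theorem}\label{thm:unordered}
Suppose that every $Z_k$ is one of the sets $\tilde Z_l$. Then the Poisson bracket $\{p,\tilde p\}$ vanishes on $T^*X$. If moreover $\tilde p$ is a constant multiple of $p$ over $X$, then $L$ and $\tilde L$ are equivalent.
\end{theorem}

The additional hypothesis follows from $\{p,\tilde p\}=0$ when $\tilde g$ is conformal to $g$. It also follows when the only quadratic first integrals of the geodesic flow of $g$ in $X$ are the multiples of $p$, which is the generic case \cite{KrM}.

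\begin{remark}\rm
On the square $(0,\pi)^2$, the operators $-\partial_1^2-t\partial_2^2$, $t>0$, have a common eigenbasis. So the additional hypothesis in Theorem \ref{thm:unordered} cannot be dropped. Next, $-\Delta+q(x_2)$ has eigenfunctions $\sin(jx_1)f(x_2)$ with $f>0$, whose nodal sets do not depend on $q$. So an arbitrary infinite family of nodal sets does not suffice.
\end{remark}

\paragraph{A microlocal inequality.} Both theorems rest on a statement about a single sequence of nodal sets. Write $S^*M=\{p=1\}$ and extend $u_k$ by zero. There are probability measures $\nu_k$ on $S^*M$ such that
\[
\langle Au_k,u_k\rangle=\int\sigma_A\,d\nu_k+o(1)
\]
for every classical pseudodifferential operator $A$ of order zero with principal symbol $\sigma_A$ \cite{CdV}. Over $X$, the weak limits of the $\nu_k$ are the semiclassical measures of the $u_k$ for the parameter $h=1/\lambda_k$. They are invariant under the geodesic flow as long as it stays in $X$ \cite[Chapter 5]{Z}.

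\begin{theorem}\label{thm:micro}
Let $Y\subset X$ be open and let $k_j,l_j\to\infty$ be such that
\[
Z_{k_j}\cap Y=\tilde Z_{l_j}\cap Y,\qquad \tilde\lambda_{l_j}/\lambda_{k_j}\to\kappa\in(0,\infty),\qquad \nu_{k_j}\to\nu .
\]
Then $\tilde p\ge\kappa^2$ on $\supp\nu\cap S^*Y$.
\end{theorem}

\section{Local reconstruction}\label{sec:local}

Let $u\not\equiv0$ be a real solution of a second-order elliptic equation with smooth real coefficients in a connected open set. Its singular set $\{u=0,\ \nabla u=0\}$ is closed and has Hausdorff dimension at most $n-2$ \cite{HS}. Such a set does not disconnect the domain.

Suppose that $v$ solves another such equation and has the same zeros. Off the two singular sets, $v/u$ extends to a continuous function without zeros. Hence \emph{$uv$ does not change sign}.

\subsection{Constant coefficients}

In this subsection $p$ and $\tilde p$ are positive definite quadratic forms on $\R^n$, $\kappa>0$ and $D=-i\nabla$.

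\begin{proposition}\label{prop:const}
Let $U,V\not\equiv0$ be real functions on $\R^n$ such that
\[
p(D)U=U,\qquad \tilde p(D)V=\kappa^2V,\qquad UV\ge0 .
\]
If $U$ is tempered, then $\tilde p\ge\kappa^2$ on $\supp\hat U$.
\end{proposition}

Nothing is assumed about the growth of $V$. The inequality can be strict, as for $p=\tilde p=|\xi|^2$, $U=\sin x_1$ and $V=e^{x_2/2}\sin x_1$.

The idea is easiest to see for trigonometric polynomials. Let $G$ be the greatest common divisor of $U$ and $V$. Since $UG$ has one sign, it has nonzero mean, so $G$ has a frequency on $\{p=1\}$. By strict convexity of this ellipsoid and additivity of Newton polytopes, $U/G$ is constant. The same holds for $V/G$. In general we replace Newton polytopes by scaling limits of $\log|U|$, $\log|V|$ and $\log|G|$.

Since $\hat U$ has compact support, $U$ is an entire function of exponential type. We first prove the same for $V$.

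\begin{lemma}\label{lem:type}
Under the hypotheses of Proposition \ref{prop:const}, $V$ is entire of exponential type.
\end{lemma}

\begin{proof}
Choose affine coordinates in which $\tilde p=|\xi|^2$ and $U(0)\neq0$. The function $H(x,s)=V(x)e^{\kappa s}$ is harmonic in $\R^{n+1}$, and $UH\ge0$. In this proof $B_R$ is the ball of radius $R$ about the origin of $\R^{n+1}$, and $m(R)=\log\sup_{B_R}|H|$. By the Poisson formula, $H$ is entire and
\begin{equation}\label{eq:cx}
|H(z)|\le Ce^{m(4R)}\qquad\text{for }z\in\C^{n+1},\ |z|\le R.
\end{equation}
So it suffices to prove that $m(R)\le CR$ for $R\ge1$.

The homogeneous parts of $U$ satisfy $|U_d(x)|\le C(A|x|)^d/d!$. On a sphere about the origin, $U_d$ is orthogonal to the homogeneous parts of $H$ of degree greater than $d$. For $0<\eps\le1$, the sum of the other parts has quadratic mean at most $\eps^{-d}e^{m(\eps R)}$ on $\partial B_R$. Summing over $d$, integrating in the radius and using $UH\ge0$, we get
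\begin{equation}\label{eq:mean}
\int_{B_R}|UH|\le CR^{n+1}e^{AR/\eps+m(\eps R)} .
\end{equation}
Cartan's minimum modulus estimate \cite[Lecture 11]{Le}, applied on the lines through the origin, gives
\begin{equation}\label{eq:cartan}
\big|B_R\cap\{|U|\le e^{-CRt}\}\big|\le Ce^{-t}R^{n+1},\qquad R,t\ge1 .
\end{equation}

\emph{Step 1: $m(R)\le CR^2$.} Let $0<\delta\le1$. Apply the mean value property to $H$ on balls of radius $\delta$, and split the integral according to the size of $U$. Using \eqref{eq:mean} and \eqref{eq:cartan} on $B_{2R}$, with $\eps=1/R$, we find
\[
e^{m(R)}\le C_0\,\delta^{-n-1}\big(e^{C_0Rt+C_0R^2}+R^{n+1}e^{-t+m(R+\delta)}\big).
\]
Suppose that $m=m(R)\ge C_1R^2$ with $C_1$ large. Take $\delta=1/m$ and $t=m/(4C_0R)$. The first term contributes at most $e^m/2$, and $t\ge\sqrt{C_1m}/(4C_0)$ is much larger than $\log m$. Therefore
\[
m(R+1/m)\ge m+t/2=\big(1+(8C_0R)^{-1}\big)\,m .
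\]
If $m(R_0)\ge4C_1R_0^2$ for some $R_0\ge1$, we iterate this inequality from $R_0$. The values of $m$ grow geometrically, and the increments of the radius add up to less than $R_0$. This is impossible, since $H$ is bounded on $B_{2R_0}$.

\emph{Step 2: $m(R)\le CR$.} Suppose not. By Step 1, the function $m(R)R^{-1}(1+R/j)^{-2}$ attains its maximum over $R\ge1$ at some $R_j$. Put $m_j=m(R_j)$. Then $m_j/R_j\to\infty$, $R_j\to\infty$, and
\[
m(sR_j)\le\max(s,s^3)\,m_j\qquad\text{whenever } sR_j\ge1 .
\]
By \eqref{eq:cx}, the functions $\phi_j=m_j^{-1}\log|H(R_j\,\cdot)|$ are locally uniformly bounded above in $\C^{n+1}$. Also $\phi_j(x_j)=1$ for some $x_j\in\bar B_1$.

Use \eqref{eq:mean} and \eqref{eq:cartan} with $R=2R_j$, $\eps=1/8$ and $t\to\infty$ slowly. They show that $B_2\cap\{\phi_j>1/2\}$ has measure $o(1)$. Hence there are real unit vectors $e_j$ such that the subharmonic function $\varphi_j(\zeta)=\phi_j(x_j+\zeta e_j)$ is at most $1/2$ on $[-1,1]$, outside a set of length $o(1)$. Estimating by harmonic measure in the two half discs gives
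\[
\limsup_j\varphi_j(\zeta)\le\tfrac12+C|\Im\zeta|\qquad\text{for }|\zeta|\le\tfrac12,\ \Im\zeta\ne0 .
\]
The mean value inequality on a small circle and Fatou's lemma now contradict $\varphi_j(0)=1$.
\end{proof}

We use three standard facts on plurisubharmonic (psh) functions, which are always assumed not to be identically $-\infty$. Limits are taken in $L^1_{\rm loc}$, and $h_K(y)=\max_{\xi\in K}\xi\cdot y$.

\begin{itemize}
\item[(P1)] A sequence of psh functions on a domain that is locally uniformly bounded above either tends to $-\infty$ locally uniformly or has a subsequence with a psh limit. If $\phi_j\to\phi$ and $z_j\to z$, then $\limsup\phi_j(z_j)\le\phi(z)$ \cite[Theorem 4.1.9]{H}.
\item[(P2)] If $\phi$ is psh and at most $A$ in $\{|z|<2\}$, where $A\ge0$, and $\phi\le0$ at the real points, then $\phi\le CA|\Im z|$ for $|z|<1/2$. This is the harmonic measure estimate in a half disc.
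\item[(P3)] Let $\phi\le C|\Im z|$ be psh on $\C^n$. Then $\lim_{t\to\infty}t^{-1}\sup_{x\in\R^n}\phi(x+ity)=h_K(y)$ for a compact convex set $K=K(\phi)$, and $\phi\le h_K(\Im z)$. Every limit $\phi'$ of $t^{-1}\phi(t\,\cdot)$ as $t\to\infty$ satisfies
\begin{equation}\label{eq:lines}
\phi'(z)\le h_K(\Im z),\quad\text{with equality if } z=\zeta x,\ \zeta\in\C,\ x\in\R^n.
\end{equation}
The last statement also holds for $\phi=\log|U|$, where $K$ is the convex hull of the symmetric set $\supp\hat U$. See \cite[Sections 16.1--16.3]{H} and \cite{HSi}.
\end{itemize}

A \emph{rescaling} of $\phi$ is a function $s^{-1}\phi(x+s\,\cdot)$ with $x\in\R^n$ and $s>0$. A tuple of functions is rescaled with the same $x$ and $s$ in each entry.

\begin{lemma}\label{lem:flat}
(a) Let $\psi$ be psh in a complex neighborhood of the closure of a real ball $O$. There are $e\in O$ and $\eta\in\R^n$ such that $s^{-1}(\psi(e+s\,\cdot)-\psi(e))$ converges, along a sequence $s\to0$, to a psh function on $\C^n$ that is at most $\eta\cdot\Re z+C|\Im z|$.

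(b) Let $\phi^1,\dots,\phi^N\le C|\Im z|$ be psh on $\C^n$. Some limit of rescalings of this tuple has the form $(h_{K_1}(\Im z),\dots,h_{K_N}(\Im z))$ with compact convex sets $K_i$.
\end{lemma}

\begin{proof}
(a) By (P2), $\psi(x_1)>-\infty$ for some $x_1\in O$. For large $\Lambda$, the upper semicontinuous function $\psi(x)-\Lambda|x-x_1|^2$ attains its maximum over $\bar O$ at some $e\in O$. Apply (P2) near $e$ to $\psi(z)-\Lambda\Re\,(z-x_1)\cdot(z-x_1)$ minus this maximum. With $\eta=2\Lambda(e-x_1)$ we obtain
\[
\psi(e+z)-\psi(e)\le\eta\cdot\Re z+C|\Im z|+C|z|^2
\]
for small $z$. The claim follows from (P1).

(b) By (P3), after passing to a limit of rescalings, we may assume that all $\phi^i$ vanish on $\R^n$. Let $\mathcal F$ be the closure of the set of rescalings of this tuple. By (P1), $\mathcal F$ is compact, and the entries of its members vanish on $\R^n$ and are at most $C|\Im z|$. The functional
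\[
\sum_i\int_{|y|=1}h_{K(\phi^i)}(y)\,dy
\]
is lower semicontinuous on $\mathcal F$, because bounds of the form $\phi\le h_K(\Im z)$ pass to limits. Choose a minimizer. Let $\phi$ be one of its entries and $h=h_{K(\phi)}$.

Suppose that $\phi(x_1+iy_1)<h(y_1)$ at some point. For real $x,y$, the function $\phi(x+\zeta y)-h(y)\Im\zeta$ is subharmonic and nonpositive in $\Im\zeta>0$. By upper semicontinuity, it is bounded above by a negative constant for $(x,y,\zeta)$ near $(x_1,y_1,i)$. Comparison with the harmonic measure of a small disc about $i$ yields $c>0$ such that
\[
\phi(x+ity)\le t\,(h(y)-c)\qquad\text{for $(x,y)$ near $(x_1,y_1)$ and }0<t<\tfrac12 .
\]
Take a limit of rescalings at $x_1$ with $s\to0$. This lowers $h$ by at least $c$ near $y_1$, and does not increase any of the support functions. That contradicts minimality. Hence $\phi=h(\Im z)$.
\end{proof}

Let $r_j\to\infty$, and let $F_j$ be entire functions that are real on $\R^n$. We say that $F_j$ \emph{has body $K$} if
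\[
r_j^{-1}\log|F_j(r_jz)|\to h_K(\Im z).
\]
The compact convex set $K$ is then symmetric about the origin. By (P1), $|F_j(z)|\le e^{h_K(\Im z)+o(r_j)}$ for $|z|=O(r_j)$.

\begin{lemma}\label{lem:body}
Let $P$ be a complex polynomial of degree two. Suppose that $P(D)F_j=0$ and that $F_j$ has body $K$.

(a) $P$ vanishes at every extreme point of $K$.

(b) If $G_j$ has body $K'$ for the same $r_j$, and $F_jG_j$ does not change sign on $\R^n$, then $P$ has a zero in $K'$.
\end{lemma}

\begin{proof}
(a) Exposed points are dense among extreme points. So let $\xi=\nabla h_K(y)$, where $y$ is a point of differentiability of $h_K$. Then $h_K(y)=\xi\cdot y$. Given $\eps>0$, choose $\delta>0$ such that $h_K(y')-\xi\cdot y'\le\eps\delta/2$ for $|y'-y|\le\delta$. Let $z_j$ maximize
\[
r_j^{-1}\log|F_j(r_jz)|-\xi\cdot\Im z-\eps|z-iy|\qquad\text{over }|z-iy|\le\delta .
\]
The maximum is at least $-o(1)$, so (P1) gives $|z_j-iy|\le3\delta/4$ for large $j$. Consequently
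\[
|F_j(r_jz_j+w)/F_j(r_jz_j)|\le e^{\xi\cdot\Im w+\eps|w|},\qquad|w|\le\delta r_j/4 .
\]
Pass to limits as $j\to\infty$ and then as $\eps\to0$. We obtain an entire solution of $P(D)F=0$ with $F(0)=1$ and $|F(w)|\le e^{\xi\cdot\Im w}$. By Liouville's theorem $F=e^{-i\xi\cdot w}$, so $P(-\xi)=0$. Since $K=-K$, this proves (a).

(b) We drop the index $j$. Suppose that $P$ has no zero in $K''=\{\xi\in\R^n:\dist(\xi,K')\le d_0\}$, where $d_0>0$. Fix a small $\delta>0$ and let $N=2\lfloor\delta r/2\rfloor$. Take cutoffs $0\le\chi\le1$, supported in $|x|\le r$ and equal to $1$ for $|x|\le r/2$, such that
\[
|\partial^\gamma\chi|\le(C\delta)^{|\gamma|},\qquad|\gamma|\le N .
\]
They are obtained by convolving an indicator function with $N$ mollifiers of radius $r/(4N)$. The constants $C$ below do not depend on $\delta$.

For $\xi\in K''$ write $P(\xi+D)=P(\xi)(1-T(D))$, where $T(0)=0$. The operator $T(D)$ fixes $e^{-i\xi\cdot x}F$. Therefore
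\[
|\widehat{\chi F}(\xi)|=\Big|\int e^{-i\xi\cdot x}F\;T(-D)^{N/2}\chi\,dx\Big|\le e^{o(r)}(C\delta)^{N/2},\qquad\xi\in K''.
\]
For $\xi\notin K''$, let $d=\dist(\xi,K')$ and choose a unit vector $\omega$ with $\omega\cdot\xi=h_{K'}(\omega)+d$. Put $b=h_{K'}(\omega)+\delta$. Cauchy's estimate on discs of radius $k/b\le r$ gives $|(\omega\cdot D)^kG|\le e^{o(r)}b^k$ on $\supp\chi$ for $k\le N$. By the Leibniz rule,
\[
|\widehat{\chi G}(\xi)|\le e^{o(r)}\Big(\frac{h_{K'}(\omega)+C\delta}{h_{K'}(\omega)+d}\Big)^N,\qquad\xi\notin K''.
\]
The $L^2$ norms of $\chi F$ and $\chi G$ are at most $e^{o(r)}$. For $\delta$ small, Parseval's formula therefore gives $|\int\chi^2FG|\le e^{-cr}$ with $c>0$.

Now $FG$ has one sign, and its gradient is at most $e^{o(r)}$ on $\supp\chi$. It follows that $|FG|\le e^{-c'r}$ for real $|x|\le r/4$, with $c'>0$. By (P2), $h_K(y)+h_{K'}(y)\le-c'+C'|y|$ for small $y$, which is false at $y=0$.
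\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:const}]
Choose coordinates in which $p=|\xi|^2$. Let $K$ be the convex hull of $\supp\hat U$. Fix $\xi_0\in\supp\hat U$, so that $|\xi_0|=1$, and let $O$ be a small real ball about $\xi_0$.

\emph{The common divisor.} Let $G$ be an entire function whose divisor is the minimum of the divisors of $U$ and $V$. This divisor is invariant under complex conjugation, so $G$ can be chosen real on $\R^n$. Near a real zero of $U$ at which $\nabla U\ne0$, the inequality $UV\ge0$ forces $V$ to vanish on the real hypersurface $\{U=0\}$, and hence on its complexification. Thus $U/G$ does not vanish at such a point. The real zeros of $U/G$ therefore lie in the singular set of $U$, and $U/G$ does not change sign. The same argument applies to $V$. So $UG$ and $VG$ do not change sign on $\R^n$.

\emph{Bodies for $U$ and $V$.} By Lemma \ref{lem:type} and (P1), the pair $t^{-1}(\log|U(t\,\cdot)|,\log|V(t\,\cdot)|)$ has a limit $(\phi,\psi)$ along a sequence $t\to\infty$. The function $\phi$ satisfies \eqref{eq:lines}. Apply Lemma \ref{lem:flat}(a) to $\psi$ and $O$, and rescale $\phi$ at the same point $e\in O$. We obtain a limit $(\phi',\psi')$ with $\psi'-\eta\cdot\Re z\le C|\Im z|$ and
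\begin{equation}\label{eq:face}
\phi'\le h_K(\Im z),\qquad \phi'(x+ite)=|t|\,h_K(e)\quad\text{for }x\in\R^n,\ t\in\R .
\end{equation}
The equality follows from (P1) and from $\phi\big((1+ist)(e+sx)\big)=s|t|\,h_K(e+sx)$. By (P1) again, \eqref{eq:face} is preserved under rescalings and their limits.

Put $W=e^{-\eta\cdot x}V$ and apply Lemma \ref{lem:flat}(b) to $(\phi',\psi'-\eta\cdot\Re z)$. A diagonal argument gives $r_j\to\infty$, $x_j\in\R^n$ and $a_j,b_j>0$ such that
\[
U_j=a_jU(x_j+\cdot)\quad\text{and}\quad W_j=b_jW(x_j+\cdot)
\]
have bodies $K_U$ and $K_W$. By \eqref{eq:face},
\begin{equation}\label{eq:KU}
K_U\subset K,\qquad h_{K_U}(e)=h_K(e).
\end{equation}

\emph{A body for $G$.} Let $G_j=G(x_j+\cdot)$ and $\theta_j=r_j^{-1}\log|G_j(r_j\,\cdot)|$. Since $G_j$ divides $U_j$, the positive currents $i\partial\bar\partial\theta_j$ have locally bounded mass.

After multiplying $G_j$ by the exponential of a real polynomial, we may assume that $\theta_j$ is bounded in $L^1$ near the origin. Indeed, in the unit ball $\theta_j$ is a Newton potential, bounded in $L^1$, plus a harmonic function. The mixed derivatives $\partial\bar\partial$ of the latter are harmonic and bounded as distributions, hence uniformly analytic near $0$. So the harmonic function is bounded near $0$ up to the pluriharmonic part of its Taylor series. That part is invariant under $z\mapsto\bar z$ and is approximated by the real part of a polynomial with real coefficients.

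Take a psh limit $\theta$ of $\theta_j$ near the origin. Apply Lemma \ref{lem:flat}(a) to $\theta$, absorb the constants and the linear term into $G_j$, and then apply Lemma \ref{lem:flat}(b). The rescalings involved leave $h_{K_U}(\Im z)$ and $h_{K_W}(\Im z)$ unchanged. After another diagonal argument, $U_j$ and $W_j$ have the same bodies as before, and their common divisor $G_j$ has a body $K_G$. The products $U_jG_j$ and $W_jG_j$ still have one sign.

\emph{Comparison of the bodies.} The function $(h_{K_U}-h_{K_G})(\Im z)$ is a limit of psh functions, since $U_j/G_j$ is entire. Thus $h_{K_U}-h_{K_G}$ is convex, even and positively homogeneous. The same holds with $K_W$ in place of $K_U$. Hence
\[
K_U=K_G+K_1,\qquad K_W=K_G+K_2
\]
with symmetric compact convex sets $K_1$ and $K_2$.

We have $(\tilde p(D-i\eta)-\kappa^2)W_j=0$. The real zeros of this polynomial lie on the boundary of the solid ellipsoid
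\[
\mathcal E=\{\xi:\tilde p(\xi)\le\kappa^2+\tilde p(\eta)\}.
\]
By Lemma \ref{lem:body}(a), the extreme points of $K_W$ lie on $\partial\mathcal E$, so $K_W\subset\mathcal E$. By Lemma \ref{lem:body}(b), $K_G$ contains a point $\xi\in\partial\mathcal E$. For $\xi'\in K_2$, both points $\xi\pm\xi'$ belong to $\mathcal E$, and strict convexity gives $\xi'=0$. Thus $K_W=K_G$. The same reasoning with the unit ball gives $K_U=K_G$.

It follows that $\tilde p\ge\kappa^2$ at every extreme point of $K_U$. By \eqref{eq:KU}, one such point $\xi_1$ satisfies $|\xi_1|\le1$ and $e\cdot\xi_1=h_K(e)\ge e\cdot\xi_0$. As $O$ shrinks, $e\to\xi_0$ and therefore $\xi_1\to\xi_0$. We conclude that $\tilde p(\xi_0)\ge\kappa^2$.
\end{proof}

\subsection{Variable coefficients}

We shall rescale at points chosen in terms of $u_k$ alone. There we have no a priori control of the second eigenfunction. The common nodal set provides it.

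\begin{lemma}\label{lem:compact}
Let $U_j$ and $V_j$ be real solutions of two second-order elliptic equations on balls exhausting $\R^n$. Suppose that the coefficients are real and converge in $C^\infty_{\rm loc}$ to those of $p(D)-1$ and $\tilde p(D)-\kappa^2$, respectively. Suppose also that $U_j\to U\not\equiv0$ in $C^\infty_{\rm loc}$, and that $U_j$ and $V_j$ have the same zeros. Then, along a subsequence, constant multiples of $V_j$ converge in $C^\infty_{\rm loc}$ to a function $V\not\equiv0$ with $UV\ge0$.
\end{lemma}

\begin{proof}
Fix $x_*$ with $U(x_*)\ne0$ and normalize so that $V_j(x_*)=U_j(x_*)$. Then $U_jV_j\ge0$. By elliptic estimates, it suffices to bound $V_j$ on each ball $B_R$ for large $j$.

\emph{Away from the singular set.} Near a point where $U\neq0$, the Harnack inequality shows that the values of $V_j/U_j$ are comparable to each other, uniformly in $j$.

The same holds near a regular zero of $U$. There the common nodal sets are smoothly converging hypersurfaces. By the boundary Harnack inequality \cite{CFMS} and the Hopf lemma, $|V_j|$ is comparable on the two sides to $A_j^\pm$ times the distance to the hypersurface, for some numbers $A_j^\pm>0$. Since $V_j$ is $C^1$, these two numbers are comparable.

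The complement of the singular set of $U$ is connected. Hence $V_j$ is bounded on compact subsets of $\{U\ne0\}$.

\emph{Near the nodal set.} Since $U$ is analytic, there are $N\ge1$ and $c>0$ such that $\max_{|\gamma|\le N}|\partial^\gamma U_j|\ge c$ on $B_{R+2}$ for large $j$. Taylor's formula gives, for $x\in B_{R+1}$ and small $r$,
\begin{equation}\label{eq:doubling}
cr^N\le\sup_{B(x,4r)}|U_j|\le C\sup_{B(x,r)}|U_j| .
\end{equation}
The van der Corput sublevel set estimate gives
\begin{equation}\label{eq:sublevel}
|B_R\cap\{|U_j|\le t\}|\le Ct^{1/N}.
\end{equation}

Let $d(x)$ be the distance from $x$ to $\{U_j=0\}$. By \eqref{eq:doubling} and the Harnack inequality, $d(x)\le C|U_j(x)|^{1/N}$ whenever $|U_j(x)|$ is small. We claim that there are $t_0,c_0>0$ with the following property: if $x\in B_{R+1}$ and $0<|U_j(x)|<t_0$, then
\begin{equation}\label{eq:step}
|U_j(x')|\ge(1+c_0)|U_j(x)|\quad\text{for some $x'$ with }|x'-x|\le d(x)/2 .
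\end{equation}
Otherwise there is a sequence of counterexamples with $d(x)\to0$ and $c_0\to0$. The functions $U_j(x+d(x)\,\cdot)/U_j(x)$ are bounded on $B_2$ by \eqref{eq:doubling}. A subsequence converges to a solution of a constant coefficient equation without lower-order terms. This solution has a local maximum equal to $1$ at the origin, so it is constant. But it vanishes at a point of the unit sphere. This proves the claim.

Starting from $x\in B_R$ with $0<|U_j(x)|<t_0$, repeat \eqref{eq:step} until $|U_j|\ge t_0$. This takes at most $C\log(1/|U_j(x)|)$ steps. The total displacement is at most $Ct_0^{1/N}$, which is less than $1$ after decreasing $t_0$. At each step $|V_j(x)|\le C|V_j(x')|$ by the Harnack inequality, because $V_j$ has no zero in $B(x,d(x))$. At the last point $V_j$ is bounded by the first part of the proof. Thus
\[
|V_j|\le C|U_j|^{-C}\quad\text{on }B_R .
\]
By \eqref{eq:sublevel}, $\int_{B_R}|V_j|^\eps\le C$ for some $\eps>0$. The local maximum estimate holds for every positive exponent \cite[Theorem 9.20]{GT}, so $V_j$ is bounded on $B_{R/2}$. Since $R$ is arbitrary, the lemma follows.
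\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:micro}]
Suppose that $\tilde p(x_0,\xi_0)<\kappa^2$ at a point of $\supp\nu\cap S^*Y$. We work in a coordinate ball in $Y$ about $x_0$. Choose a smaller ball $B\ni x_0$ and $b\in C_c^\infty(\R^n)$ such that $b(\xi_0)\ne0$ and
\begin{equation}\label{eq:bad}
\tilde p<\kappa^2\quad\text{on }\bar B\times\supp b .
\end{equation}
Let $\chi$ be a cutoff in the coordinate ball, equal to $1$ near $\bar B$. Write $\lambda=\lambda_{k_j}$ and $w_j(x)=(\chi u_{k_j})(x/\lambda)$. Since $(x_0,\xi_0)\in\supp\nu$, there is $c>0$ such that, for large $j$,
\[
\int_{\lambda B}|b(D)w_j|^2\,dy\ge c\int_{\R^n}|w_j|^2\,dy .
\]
By Fubini's theorem, some $y_j\in\lambda B$ then satisfies
\[
\int_{\R^n}|w_j(y_j+x)|^2(1+|x|)^{-n-1}\,dx\le C\,|b(D)w_j(y_j)|^2 .
\]
Put $U_j=w_j(y_j+\cdot)/|b(D)w_j(y_j)|$. Along a subsequence, $y_j/\lambda\to x_1\in\bar B$, and $U_j$ converges weakly in the weighted $L^2$ space to a tempered function $U$. The $U_j$ solve the rescaled eigenvalue equation on balls exhausting $\R^n$, so the convergence also holds in $C^\infty_{\rm loc}$. We obtain
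\[
p(x_1,D)U=U,\qquad |b(D)U(0)|=1 .
\]
In particular $\supp\hat U$ meets $\supp b$.

Apply Lemma \ref{lem:compact} to $V_j=\tilde u_{l_j}((y_j+\cdot)/\lambda)$. It gives $V\not\equiv0$ with $\tilde p(x_1,D)V=\kappa^2V$ and $UV\ge0$. Proposition \ref{prop:const} now contradicts \eqref{eq:bad}.
\end{proof}

\section{Global reconstruction}\label{sec:global}

\subsection{Reconstruction of the principal symbol}

We use the local Weyl law. For continuous $f$ on $S^*M$, extended homogeneously of degree zero,
\begin{equation}\label{eq:weyl}
\lim_{\lambda\to\infty}\lambda^{-n}\sum_{\lambda_k\le\lambda}\int f\,d\nu_k=(2\pi)^{-n}\int_{T^*X\cap\{p\le1\}}f\,dx\,d\xi .
\end{equation}
We recall why this needs no regularity of $\partial X$. The Dirichlet heat kernel of $X$ is dominated by the heat kernel of $M$. On compact subsets of $X\times X$ the two differ by $O(t^\infty)$, with all derivatives. Hence
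\begin{equation}\label{eq:heat}
\lim_{t\to0}t^{n/2}\operatorname{Tr}(Ae^{-tL})=(2\pi)^{-n}\int_{T^*X}\sigma_A\,e^{-p}\,dx\,d\xi
\end{equation}
for $A=I$, and for $A$ of order zero with kernel compactly supported in $X\times X$. Karamata's theorem gives \eqref{eq:weyl} for $f=1$ and for $f$ compactly supported over $X$. By positivity, these two cases imply the general one.

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
By \eqref{eq:weyl} with $f=1$, applied to both operators, $\tilde\lambda_k/\lambda_k$ has a limit $\kappa\in(0,\infty)$. Let $f\ge0$ be continuous with compact support in $S^*Y\cap\{\tilde p<\kappa^2\}$. Theorem \ref{thm:micro} shows that $\int f\,d\nu_k\to0$ as $k\to\infty$ in $\mathcal K$. Since $\mathcal K$ has density one, \eqref{eq:weyl} gives $f=0$. Thus $\tilde p\ge\kappa^2p$ over $Y$. Exchanging the two operators gives the opposite inequality.
\end{proof}

\subsection{Reconstruction of the potential}

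Let $\tilde u=\tilde u_l$. Off its nodal set we have the quotient identity
\[
\tilde u\,(\tilde L-\tilde E_l)w=-\operatorname{div}_{\tilde g}\big(\tilde u^2\,\nabla_{\tilde g}(w/\tilde u)\big).
\]
Multiplying by $w/\tilde u$ and integrating, we get Picone's inequality
\begin{equation}\label{eq:picone}
\int_X\big(|\nabla w|_{\tilde g}^2+(\tilde q-\tilde E_l)w^2\big)\,dV_{\tilde g}\ge0,\qquad w\in H_0^1(X\setminus\tilde Z_l).
\end{equation}
A continuous function in $H^1_0(X)$ belongs to $H^1_0$ of the set where it does not vanish. So if $Z_k=\tilde Z_l$, we may take $w=\chi u_k$ with any $\chi\in C^\infty(M)$. The choice $\chi=1$ and the symmetric argument show that, for large $k$,
\begin{equation}\label{eq:ratio}
Z_k=\tilde Z_l\quad\Longrightarrow\quad C^{-1}\le\tilde\lambda_l/\lambda_k\le C .
\end{equation}

Under the hypothesis of Theorem \ref{thm:main}(i), put $\pi(k)=k$. Under that of Theorem \ref{thm:unordered}, put $\mathcal K=\N$ and choose $\pi(k)$ with $Z_k=\tilde Z_{\pi(k)}$. In both cases $\pi:\N\to\N$ is injective. Indeed, two eigenfunctions with the same nodal set have a product of one sign and cannot be orthogonal.

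\begin{lemma}\label{lem:pot}
In either case, if $\tilde g=g$ on $X$, then $Q=\tilde q-q$ is constant on $X$.
\end{lemma}

\begin{proof}
Let $c_k=\tilde E_{\pi(k)}-E_k$. For $k\in\mathcal K$, inequality \eqref{eq:picone} and the equation for $u_k$ give
\begin{equation}\label{eq:form}
\int_X\big(|\nabla\chi|^2+(Q-c_k)\chi^2\big)u_k^2\,dV_g\ge0,\qquad\chi\in C^\infty(M).
\end{equation}
With $\chi=1$ and the symmetric argument, this yields $|c_k|\le\sup|Q|$ for $k\in\mathcal K$. For $k\notin\mathcal K$ we have $\pi(k)=k$, and the same bound follows from the min-max principle. Define
\[
\eps_k=\int_X(Q-c_k)u_k^2\,dV_g,\qquad\delta_k=\int_X(Q-c_k)^2u_k^2\,dV_g .
\]
Taking $\chi=1-s(Q-c_k)$ in \eqref{eq:form}, we get $\eps_k-2s\delta_k+Cs^2\ge0$ for all real $s$. Hence
\begin{equation}\label{eq:de}
\delta_k^2\le C\eps_k,\qquad k\in\mathcal K .
\end{equation}

We now sum over $k$. By injectivity of $\pi$, and by the variational principle for sums of eigenvalues of $L$ with the test functions $\tilde u_1,\dots,\tilde u_N$,
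\[
\sum_{k\le N}\tilde E_{\pi(k)}\ge\sum_{k\le N}\tilde E_k\ge\sum_{k\le N}E_k+\sum_{k\le N}\langle Q\tilde u_k,\tilde u_k\rangle .
\]
Therefore
\[
\sum_{k\le N}\eps_k\le\sum_{k\le N}\langle Qu_k,u_k\rangle-\sum_{k\le N}\langle Q\tilde u_k,\tilde u_k\rangle=o(N),
\]
because by \eqref{eq:weyl} both sums, divided by $N$, tend to the mean value of $Q$ over $X$. The $\eps_k$ and $\delta_k$ are bounded and $\mathcal K$ has density one. So \eqref{eq:de} implies that $\delta_k\to0$ along a set of density one.

Let $\chi\in C_c^\infty(X)$, $T=\chi^2\,\nabla Q\cdot\nabla$ and $w_k=(Q-c_k)u_k$. Then
\[
(L-E_k)w_k=-2\nabla Q\cdot\nabla u_k-u_k\Delta_gQ,\qquad
\langle(L-E_k)w_k,Tu_k\rangle=\langle w_k,[L,T]u_k\rangle .
\]
The commutator has order two and compact support, so $\|[L,T]u_k\|\le C\lambda_k^2$. It follows that
\[
\lambda_k^{-2}\|\chi\,\nabla Q\cdot\nabla u_k\|^2\le C\delta_k^{1/2}+C\lambda_k^{-1}.
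\]
The left side equals $\int\chi^2\langle dQ,\xi\rangle_g^2\,d\nu_k+o(1)$. Averaging over $k$ and using \eqref{eq:weyl}, we obtain $\chi\,dQ=0$. Since $X$ is connected, $Q$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
Part (ii) with $Y=X$ gives $\tilde p=\alpha p$. Replace $\tilde L$ by $\alpha^{-1}\tilde L$ and apply Lemma \ref{lem:pot}.
\end{proof}

\subsection{Reconstruction from unordered nodal sets}

\begin{proof}[Proof of Theorem \ref{thm:unordered}]
By \eqref{eq:ratio}, the ratios $\kappa_k=\tilde\lambda_{\pi(k)}/\lambda_k$ lie in a compact interval $I\subset(0,\infty)$ for $k\ge k_0$. On the space of triples $(s,\kappa,\omega)\in(0,\infty)\times I\times S^*X$, consider the measures
\[
\mu_h=(2\pi h)^n\sum_{k\ge k_0}\delta_{h\lambda_k}\otimes\delta_{\kappa_k}\otimes\nu_k .
\]
Let $\mu$ be a vague limit along a sequence $h\to0$. By \eqref{eq:weyl}, its image under $(s,\kappa,\omega)\mapsto s\omega$ is the measure $dx\,d\xi$ on $T^*X$. By Theorem \ref{thm:micro}, $\tilde p(\omega)\ge\kappa^2$ on $\supp\mu$. On the other hand, injectivity of $\pi$ and \eqref{eq:heat} for $\tilde L$ give
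\[
\int e^{-s^2\kappa^2}d\mu\le\lim_{h\to0}(2\pi h)^n\operatorname{Tr}e^{-h^2\tilde L}
=\int_{T^*X}e^{-\tilde p}\,dx\,d\xi=\int e^{-s^2\tilde p(\omega)}d\mu .
\]
Hence $\tilde p(\omega)=\kappa^2$ on $\supp\mu$.

We have $\int\{p,f\}\,d\nu_k\to0$ for every $f\in C_c^\infty(S^*X)$. So $\mu$, and with it $\supp\mu$, is invariant under the local geodesic flow in $\omega$, with $s$ and $\kappa$ fixed. It follows that $\{p,\tilde p\}=0$ on the projection of $\supp\mu$ to $S^*X$. This projection is dense, which proves the first assertion. The second follows from Lemma \ref{lem:pot} after dividing $\tilde L$ by a constant.
\end{proof}

\section{Applications to membranes and surfaces}\label{sec:appl}

\subsection{Vibrating membranes}

For a membrane modeled by \eqref{eq:L}, $\rho$ is the mass density, $a$ is the possibly anisotropic tension, and $c$ describes an elastic restoring force. Knowledge of $\rho$ or of $a$ removes the function $\tau$ from the gauge.

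\begin{corollary}
Let $X\subset\R^n$ be any bounded domain. Suppose that $(\rho,a,c)$ and $(\tilde\rho,\tilde a,\tilde c)$ satisfy $Z_k=\tilde Z_k$ for all $k$ in a set of density one. If $\tilde\rho=\rho$ or $\tilde a=a$, then
\[
\tilde a/\tilde\rho=\alpha\,a/\rho,\qquad\tilde c=\alpha c+\beta\qquad\text{in }X
\]
for constants $\alpha>0$ and $\beta\in\R$. When $a$ and $\tilde a$ are scalar, the same conclusion holds if instead every $Z_k$ is one of the $\tilde Z_l$.
\end{corollary}

\begin{proof}
The operators are equivalent by Theorem \ref{thm:main} or Theorem \ref{thm:unordered}. The operator \eqref{eq:L} determines $(\rho,a)$ up to a common constant factor, which can be absorbed into $\tau$. So the coefficients are related by \eqref{eq:gauge2}, and either hypothesis forces $\tau$ to be constant.
\end{proof}

In particular, on every bounded domain the unordered family of nodal sets of $-\Delta+q$ determines $q$ up to an additive constant.

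\subsection{Surfaces of negative curvature}

For the Laplace--Beltrami operator of a closed connected manifold, Theorem \ref{thm:main} says that the nodal sets determine the metric up to a constant factor. On surfaces of negative curvature, far fewer nodal sets suffice.

\begin{corollary}
Let $g$ and $\tilde g$ be metrics of negative curvature on a closed connected oriented surface. Suppose that $-\Delta_g$ has a sequence of real eigenfunctions, with eigenvalues tending to infinity, each of which has the same nodal set as some real eigenfunction of $-\Delta_{\tilde g}$. Then $\tilde g$ is a constant multiple of $g$.
\end{corollary}

\begin{proof}
By \eqref{eq:ratio} we may pass to a subsequence along which both sequences of eigenvalues increase strictly and their ratio tends to some $\kappa^2\in(0,\infty)$. We complete the eigenfunctions to eigenbases, and we may assume that both sequences of measures converge. By the theorem of Dyatlov, Jin and Nonnenmacher \cite{DJN}, every semiclassical measure on such a surface has full support in the unit cotangent bundle. Theorem \ref{thm:micro} gives $\tilde p\ge\kappa^2p$. Exchanging the metrics gives $p\ge\kappa^{-2}\tilde p$.
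\end{proof}

\end{document}
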